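\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\KO}{\operatorname{KO}}
\newcommand{\BO}{\operatorname{BO}}
\newcommand{\BU}{\operatorname{BU}}
\newcommand{\MO}{\operatorname{MO}}
\newcommand{\bu}{\operatorname{bu}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\ord}{\operatorname{ord}}

\begin{document}

\title[The Sullivan Conjecture for Complete Intersections]
{Transfer, the Sullivan Orientation, and the Classification of Complete Intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}


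\begin{abstract}
We prove the Sullivan conjecture on complete intersections: in every complex
dimension at least three, a smooth complete intersection is determined up to
diffeomorphism by its total degree, Pontrjagin classes and Euler
characteristic. Equivalently, the Euler characteristic and the image of the
Sullivan orientation in the KO-homology of projective space are a complete
set of invariants. The proof compares classes in twisted stable cohomotopy,
one prime at a time. Degrees prime to $p$ are treated by the
Becker--Gottlieb transfer. For the remaining degrees we show that the $p$-th
power map of projective space multiplies the depth of a congruence modulo
Adams filtration by $p$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\Delta(X)\in \KO_*(X)\otimes\Z[\frac12]$ denote the orientation that
Sullivan attached to a closed oriented manifold \cite{sullivan}. Banagl
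\cite{banagl} showed that this class, and Siegel's extension of it to Witt
spaces, is preserved by bundle transfer and by Gysin restriction. One can
therefore follow it as a projective variety is cut down by transverse
hypersurfaces. Its analytic counterpart is studied in \cite{abp}, and Tan
\cite{tan} has identified its Pontrjagin character, the $L$-class, in
Hodge-theoretic terms for all compact varieties. The present paper asks how
much of a variety this class remembers.

The basic varieties obtained by cutting are the complete intersections
$X_n(\bd)\subset\CP^{n+r}$, the transverse intersections of smooth
hypersurfaces of degrees $\bd=(d_1,\dots,d_r)$. By an observation of Thom,
the diffeomorphism type depends only on $n$ and $\bd$. It does not determine
$\bd$ \cite{lw}. Let $\iota:X_n(\bd)\to\CP^\infty$ classify the hyperplane
class $x$. The group $\KO_{2n}(\CP^\infty)\otimes\Z[\frac12]$ is
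torsion-free, so $\iota_*\Delta(X_n(\bd))$ carries the same information as
the image of the $L$-class. This information consists of the total degree
$d=d_1\cdots d_r$ and the Pontrjagin classes, regarded as integer multiples of
powers of $x$. The \emph{Sullivan conjecture} (see \cite{kreck}, \cite{cn})
asserts that for $n\geq3$ these data and the Euler characteristic determine the
diffeomorphism type. We prove it (Theorem \ref{thm.main}):

\begin{thm*}
For smooth complete intersections $X$ and $X'$ of complex dimension $n\geq3$,
the following are equivalent.
\begin{enumerate}
\item $X$ and $X'$ are diffeomorphic.
\item $X$ and $X'$ are homeomorphic.
\item $X$ and $X'$ have the same total degree, Pontrjagin classes and Euler
characteristic.
\item $\iota_*\Delta(X)=\iota_*\Delta(X')$ and $\chi(X)=\chi(X')$.
\end{enumerate}
\end{thm*}

For $n=3$ this follows from the classification of simply connected
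$6$-manifolds. Kreck and Traving \cite[\S8]{kreck} proved it when
\[ \ord_p d\geq\frac{2n+1}{2(p-1)}+1
   \quad\text{for all primes $p$ with } p(p-1)\leq n+1 . \]
Classification up to homeomorphism was obtained by Fang and Klaus \cite{fk}
for $n=4$ and by Fang and Wang \cite{fw} for $n=5,6,7$. Crowley and Nagy
\cite{cn} proved the conjecture for $n=4$, and Baraglia \cite{baraglia}
verified its prediction for the $\alpha$-invariant. To our knowledge, the
conjecture was open in every dimension $n\geq5$.

By Kreck's modified surgery, one has to show that two bordism classes agree.
They are represented by products of fiberwise power maps of line bundles over
$\CP^n$, a description that we take from \cite{cn}. Their difference may lie in
the cokernel of $J$, which is not known in general. Kreck and Traving observed
that each factor $p$ of $d$ raises Adams filtration by one, so that the
difference vanishes when there are about $n/(p-1)$ such factors. In the
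difficult case there are only about $2\log_pn$.

We obtain the missing filtration from the power map
$[z_i]\mapsto[z_i^p]$ of projective space. The degrees divisible by $p$ form a
new multidegree after division by $p$, and their contribution is pulled back
along this map. We factor the map through weighted projective spaces and show
that it turns a congruence modulo Adams filtration $i$ into a congruence modulo
filtration about $pi$ (Proposition \ref{prop.power}). To state such
congruences one needs canonical approximate orientations of bundles that are
only approximately trivial. Their construction loses a logarithmic amount of
filtration, and the $2\log_p n$ factors just mentioned pay for that loss.

Two further ingredients have well-known antecedents. Section
\ref{sec.transfer} is a variant of the Becker--Gottlieb proof of the Adams
conjecture \cite{bg}; compare also \cite{bm}. The use of the calculations of
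Stong and Singer to produce high Adams filtration in Section \ref{sec.orient}
follows Stolz \cite{stolz} and Burklund, Hahn and Senger \cite{bhs}.

The paper is arranged as follows. Section \ref{sec.cohomotopy} translates the
problem into stable cohomotopy. Section \ref{sec.transfer} treats degrees prime
to $p$. Congruences are introduced in Section \ref{sec.congr}, approximate
orientations in Section \ref{sec.orient}, and the power map is analyzed in
Section \ref{sec.power}. Section \ref{sec.arith} contains the $p$-adic
estimates, and Section \ref{sec.proof} completes the proof.

\section{Complete Intersections and Twisted Cohomotopy}
\label{sec.cohomotopy}

Let $Z$ be a finite connected complex with base point and $V$ a virtual bundle
of rank zero over $Z$. We write $\Gamma(Z,V)$ for the spectrum of sections of
the stable sphere bundle $S^V$, that is, the dual of the Thom spectrum
$Z^{-V}$. For a spectrum $M$, put
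\[ \pi^V(Z)=\pi_0\Gamma(Z,V),\qquad M^V(Z)=\pi_0(M\wedge\Gamma(Z,V)). \]
There are products $\pi^V\times\pi^W\to\pi^{V+W}$, and restriction to the base
point defines the \emph{degree}. We call $Z$ \emph{even} if all its cells have
even dimension. In that case $K^{-1}(Z)=0$, so stable isomorphisms of complex
bundles are unique up to homotopy. The groups then depend canonically on the
class $V\in\widetilde K(Z)$.

For a line bundle $L$ and an integer $k\neq0$, the $k$-th power map of unit
circle bundles defines a class $u_k(L)\in\pi^{L^k-L}(Z)$ of degree $k$, and
\begin{equation}\label{eq.cocycle}
u_{kl}(L)=u_k(L^l)\,u_l(L).
\end{equation}
Let $g$ be the hyperplane bundle and $y=g-1$, so that
$K(\CP^N)=\Z[y]/(y^{N+1})$. A multidegree determines
\[ V_\bd=\sum_i(g^{d_i}-g),\qquad
   U_\bd=\prod_iu_{d_i}(g)\in\pi^{V_\bd}(\CP^n). \]
Entries equal to $1$ change neither these classes nor $X_n(\bd)$, so we may give
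any two multidegrees the same length $r$.

\begin{defn}
The multidegrees $\bd,\bd'$ \emph{match} if $\prod d_i=\prod d_i'$ and
$\sum d_i^{2j}=\sum d_i'^{\,2j}$ for all $0\leq2j\leq n$.
\end{defn}

The total Pontrjagin class of $X_n(\bd)$ is
$(1+x^2)^{n+r+1}\prod(1+d_i^2x^2)^{-1}$. Hence matching means equality of total
degrees and Pontrjagin classes. From now on $n\geq3$, the multidegrees
$\bd,\bd'$ match, and
\[ \mu=V_{\bd'}-V_\bd,\qquad \sigma=1+\psi^{-1}. \]
Substituting $g=e^x$ shows that
\begin{equation}\label{eq.match}
\sigma\mu\equiv0\pmod{y^{n+1}}.
\end{equation}

Let $\BO\langle k\rangle$ be the $(k-1)$-connected cover of $\BO$ and
$\MO\langle k\rangle$ its Thom spectrum. A lift of the underlying real bundle
of $\mu$ to $\BO\langle2n\rangle$ gives a Thom class
$\rho\in\MO\langle2n\rangle^\mu(\CP^n)$. We call $\rho$ a \emph{real
orientation} if its degree is $1$. Every oriented trivialization of the real
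bundle gives one. Most of the paper is devoted to the following statement.

\begin{thm}\label{thm.cohomotopy}
There is a real orientation $\rho$ such that $\rho\,U_\bd=U_{\bd'}$ in
$\MO\langle2n\rangle^{V_{\bd'}}(\CP^n)$.
\end{thm}

\begin{prop}\label{prop.reduction}
If the conclusion of Theorem \ref{thm.cohomotopy} holds and
$\chi(X_n(\bd))=\chi(X_n(\bd'))$, then $X_n(\bd)$ and $X_n(\bd')$ are
diffeomorphic.
\end{prop}

\begin{proof}
Use coordinates $(w_0,\dots,w_n,z_1,\dots,z_r)$ on $\CP^{n+r}$. The complement of
$\{w=0\}$ is the total space of $rg$ over $\CP^n$. For generic forms $f_i$ of
degree $d_i$, the equations $z_i^{d_i}=f_i(w)$ define a smooth complete
intersection in this complement. It is the transverse preimage of the section
$(f_i)$ under the fiberwise map that represents $U_\bd$. Thus Atiyah duality
carries $U_\bd$ to the bordism class of $X_n(\bd)\to\CP^n$, with normal bundle
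identified with the pullback of $\xi=\sum g^{d_i}-(n+r+1)g$. The same holds for
$\bd'$, with $\xi+\mu$ in place of $\xi$.

Map $B=\CP^\infty\times\BO\langle n+1\rangle$ to $\BO$ by the sum of $\xi$ and the
universal bundle. The chosen lift of $\mu$ gives $X_n(\bd')$ a normal
$B$-structure, and the hypothesis says that the two $B$-manifolds are bordant.
Both maps to $B$ are $n$-connected by the Lefschetz theorem, so they are normal
$(n-1)$-smoothings. Kreck proved that two complete intersections of dimension
$n\geq3$ with equal Euler characteristics and bordant normal $(n-1)$-smoothings
are diffeomorphic \cite[\S8, Prop.~10]{kreck}; see also \cite{cn}.
\end{proof}

\section{Transfer and Degrees Prime to $p$}
\label{sec.transfer}

Fix a prime $p$. Until the proof of Theorem \ref{thm.cohomotopy} in Section
\ref{sec.proof}, spectra, classifying spaces and $K$-groups are $p$-completed,
and homology has coefficients in $\F_p$. Put
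\[ \Lambda=\Z_p[[y]],\qquad \varphi=\psi^p,\qquad z=g+g^{-1}-2 . \]
Choose a positive integer $\gamma$ that generates $\Z_p^\times$ topologically
if $p$ is odd, and let $\gamma=5$ if $p=2$. The operator
\[ \Pi f(g)=\frac1p\sum_{\zeta^p=1}f(\zeta g) \]
on $\Lambda$ fixes $g^k$ when $p\mid k$ and annihilates it otherwise. Define
$\Psi:\Lambda\to\Lambda$ by $\varphi\Psi=\Pi$. We regard elements of $\Lambda$ as
functions of $g$; thus $f(1)$ is the constant term.

Let $h(Z)$ be the group of isomorphism classes of pairs $(V,\theta)$, where $V$
is a complex virtual bundle of rank zero and $\theta\in\pi^V(Z)$ has degree
one. It is the degree zero part of the cohomology theory represented by the
fiber of the infinite loop map $J:\BU\to\operatorname{BSG}$. In particular it is a
finitely generated $\Z_p$-module, which we write multiplicatively.

\begin{prop}\label{prop.alpha}
For each integer $k$ prime to $p$ there is a natural homomorphism
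$\alpha_k:K(Z)\to h(Z)$ such that $\alpha_k(\xi)$ has underlying bundle
$\psi^k\xi-\xi$, and $\alpha_k(L)=u_k(L)/k$ for line bundles $L$.
\end{prop}

\begin{proof}
For a vector bundle $V$, let $\alpha_k(V)$ be the Becker--Gottlieb transfer,
along the projective bundle $P(V)\to Z$, of $u_k(L)/k$, where $L$ is the
tautological line bundle. The bundle $P(V\oplus W)$ is the fiberwise double
mapping cylinder of $P(V)\leftarrow Q\to P(W)$, where $Q$ carries a free
fiberwise circle action. The transfer of $Q$ vanishes, so additivity of the
transfer \cite[IV.2]{lms} gives $\alpha_k(V\oplus W)=\alpha_k(V)\alpha_k(W)$. Extend
$\Z_p$-linearly. The underlying bundle is $\psi^kV-V$ for sums of line bundles,
and hence in general by the splitting principle.
\end{proof}

On projective spaces, \eqref{eq.cocycle} and linearity give
\begin{equation}\label{eq.relations}
\alpha_k((\psi^l-1)\xi)=\alpha_l((\psi^k-1)\xi),\qquad
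\alpha_{-1}(\sigma\xi)=1,\qquad\alpha_k(1)=1.
\end{equation}
Conjugation is real linear. Hence $\alpha_{-1}(\xi)$ is induced by an oriented
trivialization of the real bundle underlying $(\psi^{-1}-1)\xi$.

\begin{lemma}\label{lem.units}
For $k$ prime to $p$ there are $\xi_k,\xi_k'\in\Lambda$ with $\Pi\xi_k=0$ such that
\[ \alpha_k(g)=\alpha_\gamma(\xi_k)\,\alpha_{-1}(\xi_k') \]
on every $\CP^N$. For odd $p$ we have $\xi_k'=0$. For $p=2$ we have
$5^{\xi_k(1)}=\pm k$.
\end{lemma}

\begin{proof}
For $k=\gamma^e$ take $\xi_k=\sum_{i<e}g^{\gamma^i}$ and $\xi_k'=0$. For $p=2$ and
$k=-\gamma^e$ take the same $\xi_k$ and $\xi_k'=g^{\gamma^e}$. These integers are
dense in $\Z_p^\times$ and $\Lambda$ is compact. So it suffices to prove that
$k\mapsto\alpha_k(g)\in h(\CP^N)$ is $p$-adically continuous.

Let $C$ be cyclic of order $p^a$ and $Z_a=S^{2N+1}/C$. If
$k\equiv k'\pmod{p^{a+b}}$, then $z^k$ and $z^{k'}$ are $C$-maps between the same
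two circles. On the single free $1$-cell of the source they differ by
$(k-k')/p^a$ times a generator. Thus $u_k(g)/k-u_{k'}(g)/k'$ becomes divisible by
$p^b$ on $Z_a$. The classes of degree zero on $Z_a$ form a finite group, so for
large $b$ this difference vanishes. Finally, the map from the telescope of the
$Z_a$ to $\CP^N$ has fiber $K(\Z[\frac1p],1)$ and is a mod $p$ homology
equivalence. Hence, for each $j$, the map $h(\CP^N)/p^j\to h(Z_a)/p^j$ is injective
when $a$ is large.
\end{proof}

We have $\Lambda=\Z_p[[z]]\oplus y\Z_p[[z]]$ and $\psi^{-1}y=z-y$. Using this basis
one checks, for $f\in y\Lambda$, that
\begin{equation}\label{eq.conj}
\begin{aligned}
&f-y\,\sigma(f)/z\in(\psi^{-1}-1)y\Lambda,\\
&f=(\psi^{-1}-1)\bigl(yf/(z-2y)\bigr)&&\text{if }\sigma f=0,\\
&f=\sigma(yf/z)&&\text{if }\psi^{-1}f=f,
\end{aligned}
\end{equation}
where all the quotients lie in $y\Lambda$.

\begin{lemma}\label{lem.conj}
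If $f\in y\Lambda$ and $\sigma f\equiv0\pmod{y^{n+1}}$, then
\[ f\equiv(\psi^{-1}-1)\zeta+cy^n\pmod{y^{n+1}} \]
for some $\zeta\in\Z_p[g]$ and $c\in\Z_p$. One can take $c=0$ unless $p=2$, $n$ is
odd and $f(-1)\neq0$.
\end{lemma}

\begin{proof}
The series $\sigma f$ is divisible by $z^{\lfloor n/2\rfloor+1}$. So the first line
of \eqref{eq.conj} gives the congruence, with $c=0$ for even $n$. For odd $n$ we
have $(\psi^{-1}-1)y^n\equiv-2y^n$, so $c$ matters only modulo $2$. If $p=2$ and
$f(-1)=0$, evaluation at $g=-1$ gives $2^nc\equiv0\pmod{2^{n+1}}$.
\end{proof}

Let $k_b$ and $k_b'$ be the numbers of entries of $\bd$ and $\bd'$ that are
divisible by $p^b$.

\begin{prop}\label{prop.same}
If $k_b=k_b'$ for all $b$, then $\rho\,U_\bd=U_{\bd'}$ for some $p$-adic oriented
trivialization $\rho$ of the real bundle $\mu$.
\end{prop}

\begin{proof}
Pair the entries of $\bd$ and $\bd'$ according to their valuations. By
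\eqref{eq.cocycle}, Lemma \ref{lem.units} and the equality of total degrees,
\[ U_{\bd'}=\alpha_\gamma(\xi)\,\alpha_{-1}(\xi')\,U_\bd,\qquad
   \mu=(\psi^\gamma-1)\xi+(\psi^{-1}-1)\xi', \]
where $\xi$ is a signed sum of series $\varphi^a\xi_k$. By \eqref{eq.match},
$\psi^\gamma-1$ annihilates $\sigma\xi$ on $\CP^n$. This operator is injective on
$\widetilde K(\CP^n)$, so Lemma \ref{lem.conj} applies to $\xi-\xi(1)$. Together with
\eqref{eq.relations} it yields
\[ U_{\bd'}=\alpha_{-1}(\xi'')\,\alpha_\gamma(cy^n)\,U_\bd . \]
We are done if $c=0$, so let $p=2$ and let $n$ be odd.

If $d$ is odd, then $\Pi\xi=0$. Moreover $\xi(1)=0$, since the total degrees
agree. Hence $\xi(-1)=0$, and we can take $c=0$.

Suppose that $d$ is even. The class $\alpha_5(cy^n)$ is pulled back from $S^{2n}$.
Its image $\kappa\in\pi_{2n}(G/O)$ satisfies $2\kappa=0$, by \eqref{eq.relations} and
$(\psi^{-1}-1)y^n=-2y^n$. The underlying real bundle of $\kappa$ is trivial,
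because $5^n-1$ is even and $|\pi_{2n}\BO|\leq2$. As $\pi_{2n}O=0$, we may regard
$\kappa$ as an element of order at most $2$ in the stable stem $\pi_{2n}$. So
$\alpha_5(cy^n)$ is a real trivialization times $1+\kappa$, with $\kappa$ supported on
the top cell. Finally $\kappa\,U_\bd=d\kappa=0$.
\end{proof}

\section{Congruences Modulo Adams Filtration}
\label{sec.congr}

We use $H\F_p$-synthetic spectra \cite{pstragowski}, \cite[\S9]{bhs} to keep
track of Adams filtration. The synthetic analog $X^{\mathrm{syn}}$ of a spectrum $X$
has homotopy groups $\pi_{k,j}$, indexed here by stem and filtration, and a
self-map $\tau$ that lowers $j$ by one. The functor $X\mapsto X^{\mathrm{syn}}$ is
symmetric monoidal, and it preserves cofiber sequences that are short exact on
homology. One has $\pi_{k,j}(X^{\mathrm{syn}}/\tau)=\Ext^{j,j+k}(\F_p,H_*X)$, with
$\Ext$ taken over the dual Steenrod algebra. The map
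$\pi_{0,j}X^{\mathrm{syn}}\to\pi_0X$ is bijective for $j=0$ and injective for $j=1$,
and its image consists of the classes of Adams filtration at least $j$.

For $X=\Gamma(Z,V)$ and $s\geq0$, put
\[ A_s^j(Z,V)=\pi_{0,j}(X^{\mathrm{syn}}/\tau^s),\qquad E^i(Z,V)=\Ext^{i,i}(\F_p,H_*X). \]
These are finite groups, $A_0^j=0$, and there are natural exact sequences
\begin{equation}\label{eq.exact}
E^{j+s}\longrightarrow A_{s+1}^j\longrightarrow A_s^j\longrightarrow
\Ext^{j+s+1,j+s}(\F_p,H_*X).
\end{equation}
The same applies to the sections that vanish on a subcomplex. We write
$\widetilde E^i$ for the group relative to the base point. We shall use the
following consequences.
\begin{enumerate}
\item[(A1)] A composite of $s$ maps that are zero on homology is zero on $A_s^j$.
\item[(A2)] An element of $A_{s+1}^j$ that vanishes in $A_s^j$ and at the base point
comes from $\widetilde E^{j+s}$. Indeed, the first map of \eqref{eq.exact} is
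injective for a point, where $A_s^j=\Z/p^s$ if $j\geq0$.
\item[(A3)] An element of $\pi_{0,j}X^{\mathrm{syn}}$ that vanishes in $A_s^j$ for all
$s$ maps to zero in $\pi_0X$.
\end{enumerate}

Define
\[ t=-1\ \text{ if }p=2,\qquad t=0\ \text{ if }p=3,\qquad t=2\ \text{ if }p\geq5. \]

\begin{lemma}\label{lem.vanish}
If $p-1$ divides $j$ and $0<j<(p-1)(i+t)$, then $\Ext^{i,i+2j}(\F_p,\F_p)=0$.
\end{lemma}

\begin{proof}
For $p=2$ this is Adams' vanishing theorem, which gives vanishing in stems
strictly between $0$ and $2i-3$ \cite[Thm.~3.4.5]{ravenel}.

Let $p$ be odd and $q=2p-2$. The May spectral sequence \cite[\S3.2]{ravenel} for
the mod $p$ Moore spectrum starts from an algebra on polynomial generators $a_k$
($k\geq1$) and $b_{k,l}$ and exterior generators $h_{k,l}$. Call the stem minus $q$
times the filtration the \emph{excess}. The $a_k$ have nonnegative excess
divisible by $q$, the generator $h_{1,0}$ has excess $-1$, and all other
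generators have excess at least $(p-2)q-2$. A monomial whose stem is $1$ modulo
$q$ contains one of these other generators. Its excess is therefore at least
$(p-2)q-3\geq tq+1$.

So $\Ext$ of the Moore spectrum vanishes in stem $2j+1$ and filtration $\geq i$.
Consequently multiplication by $a_0$ is injective on $\Ext(\F_p,\F_p)$ in stem $2j$
and filtration $\geq i$. A positive stem vanishes in high filtration
\cite[Thm.~3.4.5]{ravenel}, and the lemma follows.
\end{proof}

\section{Canonical Orientations of Small Bundles}
\label{sec.orient}

Let $\bu=\Sigma^2\operatorname{ku}$, and let $\dots\to\bu_1\to\bu_0=\bu$ be its minimal
Adams resolution. The Adams spectral sequence of $\bu$ collapses, and
\[ \pi_{2j}\bu_i=p^{\max(0,\;i+1-\lceil j/(p-1)\rceil)}\,\pi_{2j}\bu,\qquad
   \pi_{\mathrm{odd}}\bu_i=0 . \]
Put $B_i=\Omega^\infty\bu_i$. For even $Z$, the group $[Z,B_i]$ injects into
$\widetilde K(Z)$. Its image $K_i(Z)$ consists of the classes of Adams filtration at
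least $i$.

We recall the calculation of $H^*\BU\langle2k\rangle$ by Stong \cite{stong} and
Singer \cite{singer} in the following form. This algebra is generated by the
image of $H^*\BU$ together with Steenrod operations on classes of degree less
than $2k+2p-2$. The image of $H^*\BU$ is generated by classes of degrees $2a$ such
that the sum of the base $p$ digits of $a-1$ is at least $k-1$.

\begin{lemma}\label{lem.singer}
The map $B_{i+1}\to B_i$ is zero on reduced cohomology in degrees less than
$2p^{i+1}$.
\end{lemma}

\begin{proof}
Let $k=(p-1)i+1$ and consider the fibration of infinite loop spaces
\[ \BU\langle2k+2p-2\rangle\longrightarrow\BU\langle2k\rangle\longrightarrow
   \prod_{j=k}^{k+p-2}K(\Z_p,2j). \]
Let $Q$ be the quotient of $H^*\BU\langle2k\rangle$ by the ideal generated by the
reduced cohomology of the base. It is a quotient of $H^*\BU$, so it is evenly
graded. The Eilenberg--Moore spectral sequence is one of Hopf algebras. Its
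$E_2$-term is the tensor product of $Q$, in filtration $0$, with exterior and
divided power algebras on classes of filtration $-1$; see \cite{smith}. Its
differentials are generated by differentials from divided powers, of even
degree, to primitives of odd degree, which have filtration $-1$. Hence $Q$
injects into the cohomology of the fiber. By the digit condition,
$\widetilde H^*\BU$ maps to zero there below degree $2p^{i+1}$. So in this range
$H^*\BU\langle2k\rangle$ is generated by Steenrod operations on classes from the base.

The space $\Omega^\infty(\bu_i/\bu_{i+1})$ is the product of the $K(\F_p,2j)$ for
$1\leq j\leq k+p-2$. Let $P\subset H^*B_i$ be the image of its cohomology. The
fundamental classes detect the generators of $\pi_{2j}B_i$. Thus $P$ maps onto
the cohomology of $B_i\langle2k\rangle=\BU\langle2k\rangle$ in our range. Apply the
Leray--Hirsch theorem to
$B_i\langle2j+2\rangle\to B_i\langle2j\rangle\to K(\Z_p,2j)$ for $j=k-1,\dots,1$. It shows
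that $P=H^*B_i$ in the range. The reduced part of $P$ maps to zero in
$H^*B_{i+1}$.
\end{proof}

\begin{defn}
Put $c(N)=\lfloor\log_pN\rfloor$. Let $Z$ be even of dimension at most $2N$. A class
$F\in\widetilde K(Z)$ is \emph{$(N,s)$-small} if $F\in K_{c(N)+s+1}(Z)$.
\end{defn}

\begin{prop}\label{prop.orient}
For $s\geq1$ and $(N,s)$-small $F$ there are classes $\rho_s(F)\in A_s^0(Z,F)$ with the
following properties.
\begin{enumerate}
\item They are natural in $Z$, restrict to $1$ at the base point, and are
compatible with lowering $s$ or $N$. In particular $\rho_s(0)=1$.
\item If $F$ and $\xi$ are $(N,s)$-small and $k$ is prime to $p$, then
\[ \rho_s(F+\psi^k\xi-\xi)=\alpha_k(\xi)\,\rho_s(F). \]
\end{enumerate}
\end{prop}

\begin{proof}
Let $c=c(N)$, and let $Y_s$ be the $(2N+1)$-skeleton of a minimal $p$-complete
cell structure on $B_{c+s}$. By Lemma \ref{lem.singer}, the maps $Y_{s+1}\to Y_s$
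are zero on reduced homology. We construct compatible classes $\rho_s\in A_s^0(Y_s)$,
twisted by the universal bundle and equal to $1$ at the base point.

The Thom class on $Y_1$ is annihilated by the positive Steenrod operations,
which gives $\rho_1$. Given $\rho_s$, the obstruction in \eqref{eq.exact} to lifting
it vanishes at the base point. It therefore comes from reduced homology and
vanishes on $Y_{s+1}$. Choose a lift there. After multiplication by an integer
congruent to $1$ modulo $p^s$, it restricts to $1$ at the base point. This is
$\rho_{s+1}$. Define $\rho_s(F)$ by pulling back the reduction of $\rho_{s+1}$ along the
lift $Z\to Y_{s+1}$ of $F$, which is unique up to homotopy.

The remaining assertions follow from a uniqueness principle. Let
$Y_0'\leftarrow Y_1'\leftarrow\cdots$ be any tower of maps that are zero on reduced
homology, with a bundle on $Y_0'$. Let $x_s\in A_s^0(Y_s')$ be compatible classes
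that vanish at the base point. Then $x_{s+1}$ reduces to zero in $A_s^0$. Indeed,
by induction and (A2), $x_s$ comes from $\widetilde E^{s-1}(Y_s')$, and so its pullback
to $Y_{s+1}'$ is zero.

For $N'\leq N$, apply the principle to the $2N'$-skeleta of the $B_{c+s}$ and the
difference of the classes constructed for $N$ and for $N'$. This proves
compatibility with lowering $N$. For (2), lift $\psi^k$ to a self-map of the
Adams resolution. Then $(F,\xi)\mapsto F+\psi^k\xi-\xi$ is a map of towers
$B_i\times B_i\to B_i$. Apply the principle to the $2N$-skeleta of
$B_{c+s}\times B_{c+s}$ and the difference of the two sides of (2). The twisting
bundles are identified once, at the bottom of the tower. On an even complex the
choice of this identification is immaterial.
\end{proof}

\section{The Power Map}
\label{sec.power}

For $f=\sum f_jy^j\in\Q_p[[y]]$ and $\epsilon\geq0$, put
\[ v_\epsilon(f)=\inf_j\Bigl(\ord_pf_j+\frac{j\epsilon}{p-1}\Bigr),\qquad v=v_1 . \]
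This is the Gauss valuation on the disc $\ord_py\geq\epsilon/(p-1)$. It is a concave
function of $\epsilon$. For $0<\epsilon\leq1$, the map $g\mapsto g^p$ sends this disc onto
the disc with parameter $p\epsilon$. The disc with parameter $1$ is stable under
multiplication of $g$ by $p$-th roots of unity. Hence
\begin{equation}\label{eq.gauss}
v_\epsilon(\varphi f)=v_{p\epsilon}(f)\quad(0<\epsilon\leq1),\qquad
v_p(\Psi f)=v(\Pi f)\geq v(f)-1 .
\end{equation}

Fix $N$. For $k\geq0$, let $P_k$ be the weighted projective space with coordinates
$z_0,\dots,z_N$, where $z_j$ has weight $p$ if $j<k$ and weight $1$ otherwise. It
has one cell $\{z_j\neq0,\ z_{j+1}=\dots=z_N=0\}$ in each dimension $2j\leq2N$. Let
$f_k:P_k\to P_{k+1}$ raise $z_k$ to the $p$-th power; it is the identity if $k>N$.
This map is a homeomorphism on $2k$-skeleta and has degree $p$ on all higher
cells. We have $P_0=\CP^N=P_{N+1}$, and the composite $P_0\to P_{N+1}$ is the power
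map, which induces $\varphi$. Classes on $\CP^N$ will be placed on $P_{N+1}$ and
pulled back to the other $P_k$.

\begin{lemma}\label{lem.weight}
Let $F\in y\Lambda$ and let $i\geq0$ be an integer. If $v(F)>i$, then
$F\in K_i(\CP^N)$. If $v_p(F)>i+k$, then $F\in K_i(P_k)$.
\end{lemma}

\begin{proof}
The class $y^j$ comes from $\CP^N/\CP^{j-1}$. There it has filtration at least
$\lceil j/(p-1)\rceil-1$, by the description of $\pi_*\bu_i$. The maps
$f_k,\dots,f_{j-1}$ are zero on homology relative to $(2j-2)$-skeleta. So on $P_k$
the filtration increases by at least $j-k$. A factor $p$ increases it by one.
\end{proof}

The class $u_p(g)$ is zero on homology, so it has a unique lift to $\pi_{0,1}$. We
use the same name for the lift. A \emph{monomial of height $\nu$} is a product $W$
of $\nu$ classes $u_p(g^{p^b})$ and finitely many classes $\alpha_k(\xi)$ with
$\xi\in\Lambda$. It defines an element of $\pi_{0,\nu}$ on every $\CP^N$, twisted by a
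series $V(W)\in y\Lambda$. Monomials of the same height agree at the base point.

\begin{defn}
Let $W,W'$ be monomials of height $\nu$ and $F=V(W')-V(W)$. For $s\geq1$ we write
\emph{$W\equiv_sW'$ on $\CP^N$} if $F$ is $(N,s)$-small and $\rho_s(F)W=W'$ in
$A_s^\nu(\CP^N,V(W'))$. For $s\leq0$ the relation holds by convention.
\end{defn}

The maps $\psi^\gamma:P_k\to P_k$, $[z_i]\mapsto[z_i^\gamma]$, commute with the $f_k$. For
$V\in y\Lambda$, the operator $\Theta=\alpha_\gamma(V)^{-1}(\psi^\gamma)^*$ is a self-map of
$\Gamma(P_k,V)$. On the homology class belonging to the $2j$-cell it acts by $\gamma^j$.
Monomials are fixed by $\Theta$, by \eqref{eq.cocycle}, \eqref{eq.relations} and the
uniqueness of the lift of $u_p$. The classes $\rho_s(F)$ are fixed as well, by
Proposition \ref{prop.orient}(2). Hence so is $\rho_s(F)W-W'$.

\begin{lemma}\label{lem.step}
Suppose that $\delta\in A_{s+1}^\nu(P_{k+1},V)$ is fixed by $\Theta$ and vanishes in $A_s^\nu$
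and at the base point. If $k<(p-1)(\nu+s+t)$, then $f_k^*\delta=0$.
\end{lemma}

\begin{proof}
On finite groups with an endomorphism $\Theta$, passage to the summand on which
$\Theta-1$ is nilpotent is an exact functor. By (A2), $\delta$ comes from this summand
of $\widetilde E^{\nu+s}(P_{k+1},V)$. The map induced by $f_k$ on reduced cohomology
factors through that of the $2k$-skeleton. Filter the latter by degree. Only
the $2j$-cells with $0<j\leq k$ and $\gamma^j\equiv1\pmod p$ contribute to the summand.
For these $j$ we have $(p-1)\mid j$, so the contribution is zero by Lemma
\ref{lem.vanish}.
\end{proof}

\begin{prop}\label{prop.power}
Let $W,W'$ be monomials of height $\nu$ and $F=V(W')-V(W)$. Let $0\leq s'\leq s$ with
$s\geq1$, and suppose that
\begin{enumerate}
\item either $s'=0$, or $v(F)>c(N)+s'+1$ and $W\equiv_{s'}W'$ on $\CP^{N'}$ for some
$N'$ with $\min(N,s-1)\leq N'\leq N$;
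\item $v_p(F)>c(N)+s+2$;
\item $s-s'\leq(p-1)(\nu+s'+t)$.
\end{enumerate}
Then $\varphi W\equiv_s\varphi W'$ on $\CP^N$.
\end{prop}

\begin{proof}
Put $q=s-s'$. By (2) and Lemma \ref{lem.weight}, the class $F$ is $(N,s-k)$-small
on $P_k$ and on $P_{k+1}$ for $0\leq k<s$. We show by descending induction on $k$,
from $q$ to $0$, that
\[ \delta_k=\rho_{s-k}(F)W-W'\in A_{s-k}^\nu(P_k,V(W')) \]
vanishes.

If $s'=0$, then $\delta_q$ lies in the zero group. Otherwise (1) shows that
$\rho_{s'}(F)W-W'$ is defined on $P_{N+1}$ and vanishes on the $(2s-2)$-skeleton. It
therefore comes from the group relative to this skeleton. The $s'$ maps
$f_q,\dots,f_{s-1}$ are zero on relative homology, so $\delta_q=0$ by (A1).

Let $k<q$. The class $\rho_{s-k}(F)W-W'$ on $P_{k+1}$ reduces to $\delta_{k+1}=0$. It
is fixed by $\Theta$ and vanishes at the base point. By (3) we have
$k<(p-1)(\nu+s-k-1+t)$. Lemma \ref{lem.step} now gives $\delta_k=0$.
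\end{proof}

\section{Arithmetic of Matching Multidegrees}
\label{sec.arith}

Throughout this section we assume that $k_b\neq k_b'$ for some $b$. Let $A\geq0$ be
the least integer with $k_{A+1}\neq k_{A+1}'$, and put
\[ m=|k_{A+1}-k_{A+1}'|,\qquad
   \nu_a=\sum_{b>a}k_b=\sum_{b>a}k_b'\quad(0\leq a\leq A). \]
The two sums agree because $\nu_0=\ord_pd$ for both multidegrees.

\begin{lemma}\label{lem.spare}
We have $n+1\leq m(p-1)p^A$. Moreover $k_b\geq m+1$ for $1\leq b\leq A$, and
$\nu_a\geq(A-a+1)(m+1)$.
\end{lemma}

\begin{proof}
By symmetry assume $k_{A+1}'=k_{A+1}+m$. Then $\nu_A>0$, so $k_{A+1}\geq1$ and
$k_{A+1}'\geq m+1$. The sequence $k_b'$ is nonincreasing, which gives the last two
assertions.

The number $e=\frac12\sum(d_i'-d_i)$ is an integer, since the sums of squares
agree. Consider
\[ f=g^{-e}\prod_i\frac{g^{d_i'}-1}{g^{d_i}-1}. \]
We have $f(1)=1$, and the expansion of $\log f(e^x)$ involves only the differences
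of the even power sums. Hence $f\equiv1\pmod{y^{n+1}}$. In the open unit disc, the
zeros and poles of $f$ are roots of unity of $p$-power order, and the order of $f$
at a primitive $p^b$-th root is $k_b'-k_b$. So $f$ is analytic on the smallest
closed disc about $y=0$ that contains the primitive $p^{A+1}$-th roots, and it has
exactly $m(p-1)p^A$ zeros there. By Weierstrass preparation, the coefficient of
$y^{m(p-1)p^A}$ in $f$ is nonzero.
\end{proof}

For the rest of the section we exclude the case that $p=2$, $n$ is odd and $A=0$.
If $p=2$ and $A\geq1$, then $\mu(-1)=2(k_1'-k_1)=0$. So Lemma \ref{lem.conj}
provides $\zeta\in\Z_p[g]$ with
\[ \mu_0:=\mu+(\psi^{-1}-1)\zeta\equiv0\pmod{y^{n+1}}. \]
Write
\[ \sum_ig^{d_i}=\sum_{k\neq0}D_kg^k,\qquad
   \sum_ig^{d_i'}+(\psi^{-1}-1)\zeta=\sum_{k\neq0}D_k'g^k . \]
The correction term does not change the sum of the coefficients over the
exponents of a given valuation. Define monomials by
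\begin{equation}\label{eq.recursion}
\theta_a=\prod_{p\nmid k}\alpha_k(g)^{D_{p^ak}},\qquad
W_a=\theta_a\,u_p(g)^{k_{a+1}}\,\varphi W_{a+1},
\end{equation}
with $W_a=1$ for large $a$. Define $\theta_a'$ and $W_a'$ in the same way from the $D_k'$
and $k_b'$. By \eqref{eq.cocycle}, the images in cohomotopy satisfy
\begin{equation}\label{eq.WU}
(d/p^{\nu_0})\,W_0=U_\bd,\qquad(d/p^{\nu_0})\,W_0'=\alpha_{-1}(\zeta)\,U_{\bd'}.
\end{equation}
Put $\mu_a=\Psi^a\mu_0$ and $\lambda_a=\mu_a-\varphi\mu_{a+1}$. For $a\leq A$, both $W_a$ and $W_a'$
have height $\nu_a$, and $V(W_a')-V(W_a)=\mu_a$. For $a<A$, the bundle underlying
$\theta_a'/\theta_a$ is $\lambda_a$. Finally $\lambda_A(1)=\pm m$.

Define real numbers by
\[ \vartheta_a=\frac{n+1}{(p-1)p^a},\qquad w_0=\vartheta_0,\qquad w_{a+1}=\frac{w_a-1}p . \]
Then $\vartheta_a-\frac1{p-1}<w_a\leq\vartheta_a$, and $w_a<\vartheta_a$ for $a\geq1$. By Lemma
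\ref{lem.spare}, $\vartheta_a\leq mp^{A-a}$. Since $v_0(\mu_a)\geq0$, concavity and
\eqref{eq.gauss} give by induction
\begin{equation}\label{eq.weights}
v(\mu_a)\geq w_a,\qquad v_p(\mu_{a+1})\geq w_a-1,\qquad v(\lambda_a)\geq w_a-1 .
\end{equation}
Estimates of this type for $\Psi$ go back to Fleck; see \cite{wan}. Put
\[ b_p=\begin{cases}1+(1+\frac1p)m&\text{if $p$ is odd,}\\[2pt]
                    2+\frac32m&\text{if }p=2.\end{cases} \]

\begin{lemma}\label{lem.xi}
For $a<A$ there are $\xi,\xi'\in y\Lambda$ with $v(\xi),v(\xi')\geq w_a-b_p$ such that
$\theta_a'/\theta_a=\alpha_\gamma(\xi)\,\alpha_{-1}(\xi')$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem.units} we can write
$\theta_a'/\theta_a=\alpha_\gamma(\chi_a)\,\alpha_{-1}(\chi_a')$ with $\Pi\chi_a=0$, and with $\chi_a'=0$ if
$p$ is odd. Let $\sigma_*=\sigma$ if $p=2$ and $\sigma_*=1$ otherwise. Then
$\omega_a=\sigma_*\chi_a$ satisfies $\Pi\omega_a=0$ and $(\psi^\gamma-1)\omega_a=\sigma_*\lambda_a$. We first
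estimate $\omega_a$.

Put $x=\log g$ and write $\sigma_*\mu_A=\sum_{j\geq1}S_jx^j/j!$. Here $S_j\in\Z_p$, and
$S_j\in2\Z_2$ if $p=2$. The series
\[ \eta_A=S_0+\sum_{j\geq1}\frac{S_j\,x^j}{j!\,(\gamma^j-1)} \]
solves $(\psi^\gamma-1)\eta_A=\sigma_*\mu_A$ for any constant $S_0\in\Z_p$. We claim that
$v_{1+1/p}(\eta_A)\geq0$. The valuation of $x^j/j!$ on this disc is
\[ \frac j{p(p-1)}+\frac{\text{digit sum of }j}{p-1}. \]
If $p-1$ does not divide $j$, then $\gamma^j-1$ is a unit. Otherwise the displayed
number is at least $\ord_pj+1$, which equals $\ord_p(\gamma^j-1)$ for odd $p$. For
$p=2$ the missing factor $2$ is supplied by $S_j$. This proves the claim.

For $a<A$ put $\eta_a=\omega_a+\varphi\eta_{a+1}$ and $\epsilon_a=(1+\frac1p)p^{a-A}\leq1$. Then
$v_{\epsilon_a}(\eta_a)\geq0$ by \eqref{eq.gauss}, and $\Psi\eta_a=\eta_{a+1}$. Choose $S_0$ so
that $\eta_0(1)=0$. Since $(\psi^\gamma-1)\eta_0=\sigma_*\mu_0$, we then have
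$\eta_0\equiv0\pmod{y^{n+1}}$. The number $\beta=\epsilon_a\vartheta_a$ does not depend on $a$ and is
at most $(1+\frac1p)m$. We show that
\[ v(\eta_a)\geq w_a-\beta\qquad(a<A). \]
For $a=0$, the order of vanishing gives $v(\eta_0)\geq(1-\epsilon_0)\vartheta_0=w_0-\beta$. For the
inductive step, with $a+1<A$, let $\epsilon=\epsilon_{a+1}$. We know that
$v_p(\eta_{a+1})\geq w_a-\beta-1$ and $\vartheta_a-\beta=(p-\epsilon)\vartheta_{a+1}$. Concavity between
$\epsilon$ and $p$ gives
\[ v(\eta_{a+1})\geq\frac{1-\epsilon}{p-\epsilon}(w_a-\beta-1)
   \geq(1-\epsilon)\vartheta_{a+1}-\frac{\vartheta_a-w_a+1}p=w_{a+1}-\beta. \]
As $\omega_a=\eta_a-\Pi\eta_a$, it follows that $v(\omega_a)\geq w_a-\beta-1$. Now remove the
constant terms from $\chi_a$, $\chi_a'$ and $\omega_a$. For odd $p$ we take $\xi=\omega_a$ and
$\xi'=0$.

Let $p=2$, so that $v(y)=1$ and $v(z)=v(z-2y)=2$. Put $\xi=y\omega_a/z$; then
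$v(\xi)\geq w_a-\beta-2$. By \eqref{eq.conj} and \eqref{eq.relations},
$\theta_a'/\theta_a=\alpha_5(\xi)\,\alpha_{-1}(\xi'')$ for some $\xi''\in y\Lambda$. It satisfies
\[ (\psi^{-1}-1)\xi''=f:=\lambda_a-(\psi^5-1)\xi . \]
Since $v(\psi^5y-y)=3$, the operator $\psi^5-1$ raises $v$ by at least $2$. Together
with \eqref{eq.weights} this gives $v(f)\geq w_a-\beta-1$. Put $\xi'=yf/(z-2y)$. Then
$v(\xi')\geq w_a-\beta-2$. By \eqref{eq.conj}, $\xi''-\xi'$ lies in the image of $\sigma$, so
$\alpha_{-1}(\xi'')=\alpha_{-1}(\xi')$.
\end{proof}

We now fix the depths and ranges of the congruences to be proved. For
$0\leq a\leq A$, define
\begin{gather*}
i_0=\lceil\vartheta_0\rceil,\qquad i_{a+1}=\lceil(i_a-2)/p\rceil,\qquad s_a=i_a-\nu_a-t,\\
N_0=n,\qquad N_a=mp^{A-a+1}-1\quad(a\geq1).
\end{gather*}

\begin{lemma}\label{lem.numerics}
We have $s_a\leq mp^{A-a}$ and $s_A\leq0$. If $s_a>0$, then
\begin{equation}\label{eq.room}
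w_a-b_p>c(N_a)+s_a+1 .
\end{equation}
\end{lemma}

\begin{proof}
Let $l=A-a$. From $i_{a+1}\leq(i_a+p-3)/p$ we obtain by induction
\[ i_a\leq w_a+\frac{p-2}{p-1}. \]
Hence $i_a\leq\lceil\vartheta_a\rceil\leq mp^l$, and $i_a<m2^l$ if $p=2$ and $a\geq1$. Together
with $\nu_a\geq(l+1)(m+1)$ this gives the first two assertions.

Let $s_a>0$, so that $l\geq1$. We have $c(N_a)\leq l+\lceil\log_pm\rceil$. If $p=2$ and
$a=0$, this bound can be lowered by one, because $n<m2^l$. Inserting these
estimates, we see that \eqref{eq.room} follows from
\begin{equation}\label{eq.final}
\Bigl(l-\frac1p\Bigr)m>\lceil\log_pm\rceil+C,\qquad
C=\begin{cases}0&p\geq5,\\ \frac32&p=3,\\ 3&p=2,\ a\geq1,\\ 2&p=2,\ a=0.\end{cases}
\end{equation}

For $p\geq5$, \eqref{eq.final} holds for all $l,m\geq1$.

For $p=3$ it holds for $l\geq2$, and we show that $l=1$ cannot occur. By
\eqref{eq.weights}, $\ord_3m\geq w_A-1>\vartheta_A-\frac32$. For $l=1$ this gives
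\[ i_a\leq\lceil3\vartheta_A\rceil\leq\min(3m,\,3\ord_3m+5)\leq2m+2\leq\nu_a , \]
contrary to $s_a>0$.

For $p=2$, the condition $s_a>0$ implies $i_a\geq(l+1)(m+1)$. This leaves the
following cases: $l\geq4$; $l=3$ and $m\geq2$; $l=2$ and $m\geq4$; and $a=0$ with
$(l,m)=(3,1)$ or $(2,3)$. In each of them \eqref{eq.final} holds.
\end{proof}

\section{Proof of the Sullivan Conjecture}
\label{sec.proof}

\begin{prop}\label{prop.different}
Suppose that $k_b\neq k_b'$ for some $b$, and exclude the case that $p=2$, $n$ is odd
and $A=0$. Then $U_\bd=\alpha_{-1}(\zeta)\,U_{\bd'}$ on $\CP^n$.
\end{prop}

\begin{proof}
We show by descending induction on $a\leq A$ that
\[ W_a\equiv_{s_a}W_a'\quad\text{on }\CP^{N_a}. \]
There is nothing to prove if $s_a\leq0$, and this includes $a=A$. So let $a<A$ and
$s=s_a>0$. We apply Proposition \ref{prop.power} to $W_{a+1}$ and $W_{a+1}'$, with
\[ N=N_a,\qquad F=\mu_{a+1},\qquad s'=\min(s,\max(s_{a+1},0)). \]

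Suppose that $s'>0$. Then \eqref{eq.room} holds at level $a+1$. As
$c(N_a)\leq c(N_{a+1})+1$, it gives $v(F)\geq w_{a+1}>c(N)+s'+1$. Moreover
$N_{a+1}\geq s-1$ by Lemma \ref{lem.numerics}. So the induction hypothesis, restricted
to $\CP^{N'}$ with $N'=\min(N,N_{a+1})$, gives condition (1). Condition (2) follows
from \eqref{eq.weights} and \eqref{eq.room}, because $b_p>2$. Condition (3) is clear
if $s'=s$. Otherwise $I=\nu_{a+1}+s'+t$ is at least $i_{a+1}$, and since $k_{a+1}\geq2$ we
get
\[ s-s'=i_a-k_{a+1}-I\leq i_a-2-I\leq(p-1)I . \]
We conclude that $\varphi W_{a+1}\equiv_s\varphi W_{a+1}'$ on $\CP^N$.

By \eqref{eq.room} and Lemma \ref{lem.weight}, the classes $\xi,\xi'$ of Lemma
\ref{lem.xi} are $(N,s)$-small. Two applications of Proposition
\ref{prop.orient}(2) show that
\[ \rho_s(\mu_a)=(\theta_a'/\theta_a)\,\rho_s(\varphi\mu_{a+1}). \]
Multiply the congruence just obtained by $\theta_a'\,u_p(g)^{k_{a+1}}$. As
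$k_{a+1}=k_{a+1}'$, the recursion \eqref{eq.recursion} gives $W_a\equiv_sW_a'$. This
completes the induction.

On $\CP^n$ we have $\mu_0=0$. So $W_0-W_0'$ is defined in $\pi_{0,\nu_0}$, and it vanishes
in $A_s^{\nu_0}$ for $s=\max(s_0,0)$. It is fixed by $\Theta$ and vanishes at the base
point. Furthermore
\[ n<(p-1)i_0\leq(p-1)(\nu_0+s+t). \]
Take $N=k=n$ in Lemma \ref{lem.step}; then $f_k$ is a homeomorphism. Repeated
application of the lemma shows that $W_0-W_0'$ vanishes in $A_s^{\nu_0}$ for all $s$.
The proposition follows from (A3) and \eqref{eq.WU}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.cohomotopy}]
Let $M=\MO\langle2n\rangle$. The group $M^{V_{\bd'}}(\CP^n)$ is finitely generated, so it
suffices to find a real orientation for which the equation holds after
completion at each prime. We choose it at the prime $2$.

Outside the excluded case, Propositions \ref{prop.same} and \ref{prop.different}
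give a $2$-adic oriented trivialization $\rho$ of $\mu$ with $\rho\,U_\bd=U_{\bd'}$. The
group $\KO^0(\CP^n)$ has no odd torsion and $\KO^{-1}(\CP^n)$ is a finite $2$-group.
Hence $\rho$ comes from an integral trivialization.

In the excluded case $n$ is odd and $A=0$. The real bundle $\mu$ is trivial on
$\CP^{n-1}$ by Lemma \ref{lem.conj}, so it has a real orientation $\rho$. Lemma
\ref{lem.spare} gives $\nu_0\geq n+2$. Here we argue as Kreck and Traving do. The class
$\rho\,U_\bd-U_{\bd'}$ has degree zero and Adams filtration at least $n+2$. The
cofiber of the unit $S\to M$ is $(2n-1)$-connected, and its group
$\pi_{2n}\cong\pi_{2n}\BO$ has order at most $2$. It therefore contributes nothing to
stem $0$ and positive filtration in the Adams spectral sequence of
$M\wedge\Gamma(\CP^n,V_{\bd'})$. By Lemma \ref{lem.vanish}, stem $0$ in filtration at least
$n+2$ then injects into the corresponding group for the base point. Hence
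$\rho\,U_\bd-U_{\bd'}$ vanishes $2$-adically.

At an odd prime $p$, the homotopy groups of $\Omega\BO$ are concentrated in odd
degrees. So any two $p$-adic real orientations of $\mu$ agree. In particular $\rho$
agrees with the trivialization provided by Proposition \ref{prop.same} or
\ref{prop.different}, and the equation holds at $p$.
\end{proof}

\begin{thm}\label{thm.main}
Let $n\geq3$. The complete intersections $X_n(\bd)$ and $X_n(\bd')$ are diffeomorphic
if and only if they are homeomorphic, and this holds if and only if they have the
same total degree, Pontrjagin classes and Euler characteristic. The last
condition is equivalent to the equality of their Euler characteristics and of
their classes $\iota_*\Delta\in\KO_{2n}(\CP^\infty)\otimes\Z[\frac12]$.
\end{thm}

\begin{proof}
If the three invariants agree, then the multidegrees match, and the manifolds are
diffeomorphic by Theorem \ref{thm.cohomotopy} and Proposition
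\ref{prop.reduction}. Conversely, a homeomorphism preserves the generator $x$ of
$H^2\cong\Z$ up to sign. It therefore preserves $d=|\langle x^n,[X]\rangle|$. By
Novikov's theorem it preserves the rational Pontrjagin classes, and hence their
coefficients with respect to the even powers of $x$.

The Pontrjagin character is injective on $\KO_{2n}(\CP^\infty)\otimes\Z[\frac12]$. It
takes $\iota_*\Delta(X)$ to the class with components $\langle x^{n-2j}L_j(X),[X]\rangle$. These
numbers determine, and are determined by, $d$ and the coefficients of the
Pontrjagin classes.
\end{proof}

\begin{thebibliography}{99}

\bibitem{abp} P. Albin, M. Banagl, P. Piazza, \emph{Smooth atlas stratified
spaces, K-homology orientations, and Gysin maps. Part 2}, arXiv:2605.28620.

\bibitem{banagl} M. Banagl, \emph{Transfer and the spectrum-level
Siegel-Sullivan KO-orientation for singular spaces}, arXiv:2305.06045.

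\bibitem{baraglia} D. Baraglia, \emph{The alpha invariant of complete
intersections}, preprint, 2020.

\bibitem{bg} J. C. Becker, D. H. Gottlieb, \emph{The transfer map and fiber
bundles}, Topology \textbf{14} (1975), 1--12.

\bibitem{bm} G. Brumfiel, I. Madsen, \emph{Evaluation of the transfer and the
universal surgery classes}, Invent. Math. \textbf{32} (1976), 133--169.

\bibitem{bhs} R. Burklund, J. Hahn, A. Senger, \emph{On the boundaries of highly
connected, almost closed manifolds}, Acta Math. \textbf{231} (2023), 205--344.

\bibitem{cn} D. Crowley, C. Nagy, \emph{The smooth classification of
$4$-dimensional complete intersections}, Geom. Topol. \textbf{29} (2025).

\bibitem{fk} F. Fang, S. Klaus, \emph{Topological classification of
$4$-dimensional complete intersections}, Manuscripta Math. \textbf{90} (1996),
139--147.

\bibitem{fw} F. Fang, J. Wang, \emph{Homeomorphism classification of complex
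projective complete intersections of dimensions 5, 6 and 7}, Math. Z.
\textbf{266} (2010), 719--746.

\bibitem{kreck} M. Kreck, \emph{Surgery and duality}, Ann. of Math. \textbf{149}
(1999), 707--754.

\bibitem{lms} L. G. Lewis, J. P. May, M. Steinberger, \emph{Equivariant stable
homotopy theory}, Lecture Notes in Math. 1213, Springer, 1986.

\bibitem{lw} A. Libgober, J. Wood, \emph{Differentiable structures on complete
intersections I}, Topology \textbf{21} (1982), 469--482.

\bibitem{pstragowski} P. Pstr\k{a}gowski, \emph{Synthetic spectra and the cellular
motivic category}, Invent. Math. \textbf{232} (2023), 553--681.

\bibitem{ravenel} D. C. Ravenel, \emph{Complex cobordism and stable homotopy groups
of spheres}, 2nd ed., AMS Chelsea, 2004.

\bibitem{singer} W. M. Singer, \emph{Connective fiberings over BU and U}, Topology
\textbf{7} (1968), 271--303.

\bibitem{smith} L. Smith, \emph{Homological algebra and the Eilenberg--Moore
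spectral sequence}, Trans. Amer. Math. Soc. \textbf{129} (1967), 58--93.

\bibitem{stolz} S. Stolz, \emph{Hochzusammenh\"angende Mannigfaltigkeiten und ihre
R\"ander}, Lecture Notes in Math. 1116, Springer, 1985.

\bibitem{stong} R. E. Stong, \emph{Determination of $H^*(BO(k,\dots,\infty),Z_2)$ and
$H^*(BU(k,\dots,\infty),Z_2)$}, Trans. Amer. Math. Soc. \textbf{107} (1963),
526--544.

\bibitem{sullivan} D. Sullivan, \emph{Geometric topology: localization, periodicity
and Galois symmetry. The 1970 MIT notes}, Springer, 2005.

\bibitem{tan} S. Tan, \emph{Hirzebruch classes and $L$-classes of mixed Hodge
modules}, arXiv:2612.22687.

\bibitem{wan} D. Wan, \emph{Combinatorial congruences and $\psi$-operators}, Finite
Fields Appl. \textbf{12} (2006), 693--703.

\end{thebibliography}

\end{document}
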